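\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand\Q{\mathbb Q}\newcommand\R{\mathbb R}\newcommand\Z{\mathbb Z}
\newcommand\A{\mathbb A}\newcommand\Fp{\mathbb F_p}
\newcommand\bG{\mathbf G}\newcommand\bP{\mathbf P}\newcommand\bL{\mathbf L}
\newcommand\bN{\mathbf N}\newcommand\bT{\mathbf T}\newcommand\bB{\mathbf B}
\newcommand\cN{\mathcal N}\newcommand\cS{\mathcal S}\newcommand\cP{\mathcal P}
\newcommand\cH{\mathcal H}\newcommand\cY{\mathcal Y}\newcommand\sX{\mathsf X}
\newcommand\Ad{\operatorname{Ad}}\newcommand\vol{\operatorname{vol}}
\newcommand\pr{\operatorname{pr}}\newcommand\SU{\mathrm{SU}}

\begin{document}
\title{Quantum unique ergodicity for Eisenstein series in real rank one}
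\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove quantum unique ergodicity for spherical Eisenstein series on the
non-compact congruence quotients of all rank one symmetric spaces of dimension
at least four. This extends the theorem of Luo and Sarnak to complex,
quaternionic and octonionic hyperbolic spaces. On Picard modular surfaces the
result holds for the series of every cusp, with an explicit asymptotic formula.
In the other cases it holds for the series induced from characters of the Levi
subgroup, in particular for the sum over all cusps. The proof combines measure
rigidity with a bound, uniform in the spectral parameter, for the mass of the
abelian and non-abelian Fourier terms.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the distribution of the mass of Eisenstein series with large
spectral parameter. On a negatively curved manifold one expects that the
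measures $|u|^2dx$, for eigenfunctions $u$ of the Laplace operator, become
uniformly distributed as the eigenvalue grows. This is the quantum unique
ergodicity conjecture of Rudnick and Sarnak \cite{RS}. In the presence of cusps
the same question arises for the continuous spectrum.

For the modular surface it was answered by Luo and Sarnak \cite{LS}. They showed
that for compact Jordan measurable sets $\Omega_1,\Omega_2$ of positive area
\begin{equation}\label{LS}
\lim_{t\to\infty}
\frac{\int_{\Omega_1}|E(z,\frac12+it)|^2\,d\!\vol(z)}
{\int_{\Omega_2}|E(z,\frac12+it)|^2\,d\!\vol(z)}
=\frac{\vol\Omega_1}{\vol\Omega_2}.
\end{equation}
Jakobson \cite{Jak} lifted this to the unit tangent bundle. The proof unfolds
the integral of $|E|^2$ against an automorphic form to a product of
$L$-functions, and then uses subconvexity. The method has been carried over to
Bianchi groups (Koyama \cite{Koy}, Petridis and Sarnak \cite{PS}, Kim and Lee
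\cite{KL}), to Hilbert modular groups (Truelsen \cite{Tru}), and to degenerate
Eisenstein series on $\mathrm{GL}(n)$ (Zhang \cite{Zha}).

For the other groups of real rank one no such product formula is available.
Already for $\SU(2,1)$ the unipotent radical is a Heisenberg group, and the
unfolded integral involves the coefficients of theta functions of all levels. As
far as we know, the literature contains no proof of \eqref{LS} for any rank one
space of dimension at least four.

Here we treat all these spaces together. Let $X$ be a non-compact congruence
quotient, and let $E(w,\nu)$ be the Eisenstein series with coefficient $w(c)$ at
the cusp $c$. We prove that
\[
\int_\Omega|E(w,it;x)|^2\,dx\;\sim\;m(w,t)\,\frac{\vol\Omega}{\vol X}
\qquad(t\to\infty),
\]
where $m(w,t)$ is the derivative of the scattering phase. We also prove the
corresponding statement on the unit tangent bundle. For Picard modular surfaces
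$w$ is arbitrary, and $m(w,t)\sim2\|w\|^2\log t$. For the other spaces we
require $w$ to be \emph{abelian} (Definition~\ref{def-ab}). This condition holds
for $w=1$, and it is empty if $X$ has one cusp. The results are stated in
Section~\ref{sect-st}, and compared with earlier work in \S\ref{sect-comp}.

We follow the ergodic approach that Lindenstrauss \cite{Lin} introduced for cusp
forms, using the measure classification of Einsiedler and Lindenstrauss
\cite{EL}. There are two obstacles. The first is that mass might concentrate
along a large subgroup, such as $\SU(n-1,1)\subset\SU(n,1)$. In
Section~\ref{sect-hecke} we show that the value of an Eisenstein series at a
point can be recovered, with coefficients of bounded $\ell^2$-norm, from those
Hecke neighbours that lead away from a given subgroup. This works for subgroups
of any size, and in Section~\ref{sect-pf} it also yields positive entropy. The
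second obstacle is that mass might escape into the cusps. We exclude this in
Section~\ref{sect-mass}, where the non-constant Fourier terms are treated
together as a unitary representation of a $p$-adic parabolic subgroup.

\section{Preliminaries. The group $G$}

Let $\bG$ be an absolutely almost simple, simply connected, isotropic group over
$\Q$ such that $G=\bG(\R)$ is one of
\[
\mathrm{Spin}(n,1)\ (n\ge4),\qquad \SU(n,1)\ (n\ge2),\qquad
\mathrm{Sp}(n,1)\ (n\ge2),\qquad F_4^{-20}.
\]
We fix a proper parabolic $\Q$-subgroup $\bP=\bL\bN$. It is minimal over $\Q$
and over $\R$. By $\bL'$ we denote the derived group of $\bL$. It is trivial
exactly when $G=\SU(2,1)$.

We take an Iwasawa decomposition $G=NAK$ with $N=\bN(\R)$ and $\bL(\R)=MA$,
$M\subset K$. We write $A=\{a_y:y>0\}$, where $\Ad(a_y)$ acts on the Lie algebra
of $N$ with eigenvalues $y$ and possibly $y^2$, and with determinant
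$y^{2\rho}$. Let $H_0\in\mathfrak g$ satisfy $a_y=\exp(H_0\log y)$. The metric
on $G/K$ is normalized so that $H_0$ has length one. The unit (co)tangent bundle
is $G/M$, and $A$ acts on it as the geodesic flow.

\subsection{Discrete subgroups and cusps}
Let $K_f\subset\bG(\A_f)$ be a compact open subgroup, and put
$\Gamma=\bG(\Q)\cap K_f$. By strong approximation
\[
X:=\Gamma\backslash G/K=\bG(\Q)\backslash\bG(\A)/KK_f .
\]
The cusps form the finite set $\mathcal C=\bP(\Q)\backslash\bG(\A_f)/K_f$. If
$\Gamma_c$ is the stabilizer of the cusp $c$, then
\[
Z:=\bP(\Q)\backslash\bG(\A)/KK_f
=\bigsqcup_{c\in\mathcal C}\Gamma_c\backslash G/K .
\]
Let $\delta(b)$ be the adelic absolute value of the determinant of $\Ad(b)$ on
the Lie algebra of $\bN$. We fix a positive \emph{height function} $y$ on $Z$
with $y(bg)=\delta(b)^{1/2\rho}y(g)$ for $b\in\bP(\A)$, and put
$Z_Y=\{y\ge Y\}$. The $c$-component of $Z_Y$ has volume
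$v_c\int_Y^\infty y^{-2\rho-1}dy$ for a constant $v_c>0$. We fix $Y_0\ge2$ such
that $Z_{Y_0}$ embeds in $X$. For $Y\ge Y_0$ the complement
$X_Y=X\smallsetminus Z_Y$ is relatively compact.

\subsection{Good primes}\label{sect-good}
We fix a maximal $\Q$-torus $\bT\subset\bL$, with splitting field $F$, and a
Borel subgroup $\bT\subset\bB\subset\bP$ over $F$. Let $W$ be the absolute Weyl
group and $r=|W|$. Let $\rho_B$ and $\rho_L$ be the half sums of the positive
roots of $\bG$ and of $\bL$. We identify weights and coweights by a rational
$W$-invariant scalar product.

We choose integral models and write $G_p=\bG(\Q_p)$, $K_p=\bG(\Z_p)$, and so on.
A prime is \emph{good} if all these groups have good reduction and
$K_f=K_p\times K^p$. Then $G_p=P_pK_p$. A good prime is \emph{split} if it
splits completely in $F$, and we then fix an embedding $F\subset\Q_p$. For large
$R$ there are $\gg R/\log R$ split primes in $[R/2,R]$.

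Let $V$ be an irreducible representation of $\bG$ or of $\bL'$ over $F$. For
large split $p$ it has an invariant $\Z_p$-lattice that is the sum of its weight
lattices and has absolutely irreducible reduction. This lattice defines a norm
$\|\cdot\|$ on $V(\Q_p)$. If $\bar v$ is a non-zero vector in the reduction, and
$\varphi$ a non-zero linear form, then $g\mapsto\varphi(g\bar v)$ is a non-zero
regular function of bounded degree. Counting its zeros on the big Bruhat cell,
we get
\begin{equation}\label{zeros}
\varphi(g\bar v)=0\ \text{ for a proportion $O_V(1/p)$ of the
$\Fp$-points $g$ of the group.}
\end{equation}

\subsection{Semiclassical measures}\label{sect-sc}
Let $t_j\to\infty$. Let $u_j$ be eigenfunctions on $G/K$ with Laplace
eigenvalues $\rho^2+t_j^2$, bounded in $L^2_{\rm loc}$. Along a subsequence the
quantities $\langle\mathrm{Op}_{1/t_j}(\phi)u_j,u_j\rangle$ converge, for all
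test functions $\phi$ on the cotangent bundle, to $\int\phi\,d\mu$ with a Radon
measure $\mu$. We recall three properties (see \cite{Ger},
\cite[Chapter 5]{Zwo}).
\begin{enumerate}
\item[(S1)] The measure $\mu$ lives on $G/M$, is $A$-invariant, and projects to
the weak limit of $|u_j|^2dx$. Its construction commutes with isometries.
\item[(S2)] Let $u_j=\sum_ic_{i,j}u_{i,j}$ be a finite sum with
$\sum_i|c_{i,j}|^2\le C$, and let $(u_{i,j})_j$ have measure $\mu_i$. Then
$\mu\le C\sum_i\mu_i$.
\item[(S3)] If $\psi$ is smooth and real, and $e^{-it_j\psi}u_j\to f$ weakly in
$L^2_{\rm loc}$, then $\mu$ dominates the image of $|f|^2dx$ under
$x\mapsto(x,d\psi(x))$.
\end{enumerate}
Property (S2) holds because the matrix of joint measures of the $u_{i,j}$ is
positive semidefinite. For (S3) write $u_j=fe^{it_j\psi}+u_j'$. The mixed terms
tend to zero, since
$\mathrm{Op}(\phi)(fe^{it_j\psi})=\phi(x,d\psi)fe^{it_j\psi}+o(1)$ in $L^2$.

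We view $\mu$ as a right $M$-invariant measure on $G$. If the $u_j$ are
$\Gamma$-invariant, then $\mu$ descends to $\Gamma\backslash G$. We normalize it
so that its projection to $X$ is the limit of $|u_j|^2dx$.

\section{Eisenstein series}

\subsection{General facts}
We refer to \cite{MW} for this subsection. For functions on $\mathcal C$ we use
the scalar product $\langle w,w'\rangle=\sum_cv_c\,w(c)\overline{w'(c)}$. The
series
\[
E(w,\nu;g)=\sum_{\gamma\in\bP(\Q)\backslash\bG(\Q)}
w(\gamma g)\,y(\gamma g)^{\rho+\nu}
\]
converges for $\operatorname{Re}\nu>\rho$, and its meromorphic continuation is
holomorphic on $i\R$. If $w$ is the characteristic function of a cusp $c$, we
obtain the usual Eisenstein series $E_c(\nu)$ of that cusp. On $Z$ we have
\[
E(w,\nu)=w\,y^{\rho+\nu}+\bigl(\Phi(\nu)w\bigr)\,y^{\rho-\nu}+E^0(w,\nu).
\]
The scattering matrix $\Phi(\nu)$ is unitary on $i\R$. The function $E^0$ is the
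sum of all non-constant Fourier terms, abelian and non-abelian. It decreases
rapidly as $y\to\infty$. For real $t$ we put
\[
m(w,t)=-\bigl\langle\Phi(it)^{-1}\Phi'(it)w,\,w\bigr\rangle,\qquad
\cN(Y)=\cN(w,t;Y)=\int_{Z_Y}|E^0(w,it)|^2 .
\]
The Maass--Selberg relation states that, for $Y\ge Y_0$ and $t\ge1$,
\begin{equation}\label{MS}
\int_{X_Y}|E(w,it)|^2+\cN(Y)=m(w,t)+2\|w\|^2\log Y+O\bigl(\|w\|^2/t\bigr).
\end{equation}

\subsection{Abelian data}
Every function on $\mathcal C$ is left invariant under $\bN(\A_f)$.

\begin{defn}\label{def-ab}
A function $w$ on $\mathcal C$ is \emph{abelian} if it is left invariant under
$\bL'(\A_f)$. It has \emph{type} $\chi$ if moreover $w(lg)=\chi(l)w(g)$ for all
$l\in\bL(\A_f)$.
\end{defn}

The group $\bL(\A_f)$ acts on the abelian functions through a finite abelian
quotient. So each abelian $w$ is an orthogonal sum of functions $w_\chi$ of type
$\chi$, where the characters $\chi$ have finite order. The operator $\Phi(\nu)$
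sends type $\chi$ to the type conjugate to $\chi$ under the relative Weyl group.
Hence $\Phi^{-1}\Phi'$ preserves types, and
\begin{equation}\label{msum}
m(w,t)=\sum_\chi m(w_\chi,t).
\end{equation}

\subsection{The normalizing factor}
The next lemma shows that the last two terms in \eqref{MS} are negligible for
fixed $Y$.

\begin{lem}\label{lem-m}
If $w\neq0$, then $m(w,t)\to\infty$ as $t\to\infty$.
\end{lem}

\begin{proof}
Suppose that $m(w,t_j)$ is bounded above, with $t_j\to\infty$. By \eqref{MS} the
functions $E(w,it_j)$ are bounded in $L^2_{\rm loc}$. So we may assume that they
have a semiclassical measure $\mu$, which is finite on compact sets.

Take a cusp $c$ with $w(c)\neq0$. We may assume that $y^{-it_j}E(w,it_j)$ has a
weak limit $f$ on $\Gamma_c\backslash G/K$. The constant term of $f$ is
$w(c)y^\rho$, since $y^{-2it_j}$ tends weakly to zero. Let $\mu_0$ be the
measure $|f|^2dx$ on the slab $Y_0\le y<2Y_0$, placed on the graph of $d\log y$.
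It is non-zero, and $\mu_0\le\mu$ by (S3).

The graph consists of the unit vectors that point to the cusp. It injects into
$\Gamma\backslash G/M$, because an element of $\Gamma$ that maps one such vector
to another fixes the cusp. So the translates of $\mu_0$ by $a_2^{-n}$, $n\ge0$,
live on disjoint sets, and $\mu$ dominates their sum. These translates are
averages of absolutely continuous measures on expanding horospheres. By mixing
of the geodesic flow they converge to a positive multiple of the Haar measure.
Thus $\mu$ is not finite on compact sets, a contradiction.
\end{proof}

\section{Hecke relations}\label{sect-hecke}

In this section $w$ has type $\chi$, and $E=E(w,it)$. For a good prime $p$, the
character $\xi=\chi_p\delta^{it/2\rho}$ of $P_p$ is unitary, and is trivial on
$\bP(\Z_p)$, $N_p$ and $L'_p$. Let $\pi$ be the representation of $G_p$
unitarily induced from $\xi$, with spherical vector $f_0$. The formation of
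Eisenstein series commutes with $G_p$. So for each $g\in G$ there is a linear
form $\ell_g$ on $\pi$ with
\begin{equation}\label{ell}
E(gh)=\ell_g\bigl(\pi(h)f_0\bigr)\qquad(h\in G_p).
\end{equation}

\subsection{Averages over sectors}
Let $p$ be split, and let $\lambda\ne0$ be a dominant cocharacter of $\bT$. It
determines opposite parabolic subgroups $Q=L_\lambda U_\lambda\supset\bB$ and
$\bar Q=L_\lambda\bar U_\lambda$. We put
\[
a=\lambda(p),\qquad q=p^{\langle2\rho_B,\lambda\rangle},\qquad
S_k=K_pa^kK_p/K_p .
\]
Then $|S_k|\ge q^k$. For $k\ge1$ and $\kappa\in K_p$, the \emph{direction} of
$z=\kappa a^kK_p\in S_k$ is the class of $\kappa$ in $\bG(\Fp)/\bar Q(\Fp)$. It
is well defined, and each direction occurs equally often in $S_k$.

\begin{lem}\label{lem-rec}
There are numbers $\beta_1,\dots,\beta_r$ with $|\beta_i|\le1$, depending only
on $\pi$ and $\lambda$, with the following property. Let $g\in G$, and let
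$\mathcal D$ be a non-empty set of directions. Put $A_0=E(g)$, and for $k\geq 1$
let $A_k$ be the mean of $E(gz)$ over the $z\in S_k$ with direction in
$\mathcal D$. Then the sequence $(q^{k/2}A_k)_{k\ge0}$ is annihilated by
$\prod_i(1-\beta_i\Sigma)$, where $\Sigma$ is the shift
$(s_k)\mapsto(s_{k+1})$.
\end{lem}

\begin{proof}
It suffices to treat a single direction. Replacing $\ell_g$ by
$\ell=\ell_g\circ\pi(\kappa)$, we may take it to be the class of $1$. Let
$J=U_\lambda(p\Z_p)\bar Q(\Z_p)$ be its stabilizer in $K_p$. Let $\pr_J$ be the
average over $J$, and put $\mathcal U=\pr_J\pi(a)$, acting on $\pi^J$. The
factorization of $J$ gives $\mathcal U^k=\pr_J\pi(a^k)$. Hence
\[
A_k=\ell(\mathcal U^kf_0)\qquad(k\ge0).
\]

Let $I\subset J$ be the Iwahori subgroup that reduces to the Borel subgroup
opposite to $\bB$. Then $\mathcal U$ is the restriction to $\pi^J$ of the
operator $\pr_I\pi(a)$ on $\pi^I$. The double cosets of $I$ are invertible in
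the Iwahori--Hecke algebra. Therefore $\pi^I$ injects into the unnormalized
Jacquet module of $\pi$ for $\bB$, and $\pr_I\pi(a)$ corresponds to the action
of $a$ (see \cite[\S2]{Cas}). By the geometric lemma \cite[2.12]{BZ}, the
composition factors of this module are the characters
\[
\delta_B^{1/2}\cdot s\bigl(\xi\,\delta_{B\cap L}^{-1/2}\bigr),
\]
where $s\in W$ sends all positive roots of $\bL$ to positive roots. At $a$ such
a character has absolute value $q^{-1/2}p^{\langle s\rho_L,\lambda\rangle}$.
This is at least $q^{-1/2}$, since $2s\rho_L$ is a sum of positive roots.

So $\dim\pi^J\le r$, and all eigenvalues of $q^{1/2}\mathcal U$ have absolute
value at least $1$. We take for the $\beta_i$ their inverses, completed by
zeros, and apply the Cayley--Hamilton theorem.
\end{proof}

\subsection{Sectors leading away from a subgroup}\label{sect-away}
Let $V$ be a non-trivial irreducible representation of $\bG$ over $F$, with
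highest weight $\varpi$ and highest weight vector $v_+$. We take for $\lambda$ a
cocharacter that is a positive multiple of $\varpi$, and put
$d=\langle\varpi,\lambda\rangle>0$. Every other weight $\varpi'$ of $V$ has
length at most that of $\varpi$, so $\langle\varpi',\lambda\rangle<d$.

\begin{prop}\label{prop-away}
Let $p$ be split and large in terms of $V$, and let $0\ne v\in V(\Q_p)$. There
is a set $\cS(p,v)\subset S_1\cup\dots\cup S_r$, independent of $t$, such that:
\begin{enumerate}
\item[a)] $E(g)=\sum_{z\in\cS(p,v)}c_zE(gz)$ for all $g\in G$, with
coefficients that do not depend on $g$ and satisfy
$\sum_z|c_z|^2\le C_0:=2r4^r$.
\item[b)] $\|z^{-1}v\|=p^{kd}\|v\|$ for $z\in\cS(p,v)\cap S_k$.
\item[c)] If $h\in G_p$ satisfies $hv=\pm v$, and $hz=z'$ for some
$z,z'\in\cS(p,v)$, then $h\in K_p$.
\end{enumerate}
\end{prop}

\begin{proof}
We scale $v$ so that $\|v\|=1$. Call an integral vector \emph{leading} if its
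coefficient at $v_+$ is a unit. Whether $\kappa^{-1}v$ is leading depends only
on the direction of $\kappa\in K_p$. By \eqref{zeros} it is leading for at least
half of all directions. Let $\cS=\cS(p,v)$ consist of the points of
$S_1\cup\dots\cup S_r$ with these directions.

Lemma~\ref{lem-rec} gives $E(g)=\sum_{k=1}^rb_kq^{k/2}A_k$ with $|b_k|\le2^r$.
Since $A_k$ is a mean over at least $q^k/2$ points, we obtain a). If $v_1$ is
leading and $k\geq1$, then
\begin{equation}\label{lead}
p^{kd}a^{-k}v_1\ \text{ is congruent modulo $p$ to a unit multiple of }v_+ .
\end{equation}
This gives b).

In c), part b) shows that $z$ and $z'$ lie in the same $S_k$. Write
$z=\kappa a^kK_p$ and $z'=\kappa'a^kK_p$. Then
\[
h_1:=\kappa'^{-1}h\kappa=a^k\kappa_1a^{-k}\qquad\text{with }\kappa_1\in K_p,
\]
and $h_1$ maps the leading vector $v_1=\kappa^{-1}v$ to the leading vector
$v_2=\pm\kappa'^{-1}v$. By \eqref{lead}, the reduction of $\kappa_1$ fixes the
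line through $v_+$, so it lies in $Q(\Fp)$. Thus
$\kappa_1\in\bar U_\lambda(p\Z_p)L_\lambda(\Z_p)U_\lambda(\Z_p)$, and
\[
h_1=\bar u\,l\,u,\qquad \bar u\in\bar U_\lambda(\Q_p),\quad
l\in L_\lambda(\Z_p),\quad u\in U_\lambda(p\Z_p).
\]
The vector $v_3=luv_1$ is again leading, and $\bar uv_3=v_2$ is integral.

Write $\bar u=\exp(\sX_1+\sX_2+\cdots)$, where $\sX_j$ has $\lambda$-weight
$-j$. Suppose that $\sX_1,\dots,\sX_{j-1}$ are integral. As $p$ is large, the
component of $\bar uv_3$ of $\lambda$-weight $d-j$ is a unit multiple of
$\sX_jv_+$ plus an integral vector. So $\sX_jv_+$ is integral. The map
$\sX\mapsto\sX v_+$ is injective modulo $p$ on the Lie algebra of
$\bar U_\lambda$, since $p\nmid\langle\varpi,\alpha^\vee\rangle$ for the roots
$\alpha$ of $U_\lambda$. Hence $\sX_j$ is integral. By induction
$\bar u\in K_p$, and so $h\in K_p$.
\end{proof}

\noindent\emph{Remark.} Part c) is an integral analogue of Kempf's uniqueness
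theorem for the optimal destabilizing parabolic subgroup \cite{Kem}. It will be
important that the lower bound on $p$ does not depend on $v$.

\section{Statements of equidistribution results}\label{sect-st}

\subsection{General results}

\begin{thm}\label{thm-main}
Let $w\ne0$ be abelian. As $t\to\infty$, the only semiclassical measure of the
functions $m(w,t)^{-1/2}E(w,it)$ is the Haar probability measure on
$\Gamma\backslash G$. In particular, if $\Omega\subset X$ is relatively compact,
with boundary of measure zero, then
\[
\lim_{t\to\infty}\frac1{m(w,t)}\int_\Omega|E(w,it;x)|^2\,dx
=\frac{\vol\Omega}{\vol X}.
\]
\end{thm}

That no mass is lost in the limit follows from the next result. Its proof is
postponed to Section~\ref{sect-mass}.

\begin{thm}\label{thm-mass}
There are constants $C,\theta>0$, depending only on $\Gamma$, the height
function and $Y_0$, such that for all $w$ of type $\chi$, all real $t$, and all
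$Y\ge Y_0$
\[
\cN(w,t;Y)\le C\,Y^{-\theta}\,\cN(w,t;Y_0).
\]
\end{thm}

\subsection{Picard modular surfaces}
For $\SU(2,1)$ every $w$ is abelian, and we obtain the following explicit form
of Theorem~\ref{thm-main}.

\begin{prop}\label{prop-pic}
Let $G=\SU(2,1)$. For each cusp $c$, and each $\Omega$ as in
Theorem~\ref{thm-main} with positive volume,
\[
\int_\Omega|E_c(it;x)|^2\,dx\;\sim\;2v_c\,\frac{\vol\Omega}{\vol X}\,\log t
\qquad(t\to\infty).
\]
\end{prop}

\subsection{Comparison}\label{sect-comp}
The theorems in \cite{LS,Jak,Koy,PS,KL,Tru} concern $\mathrm{GL}(2)$ over number
fields. Their method gives a rate of convergence, which ours does not. Zelditch
\cite{Zel} and Bonthonneau and Zelditch \cite{BoZ} need no arithmetic
hypothesis, but they obtain equidistribution only on average over the spectrum.

For cusp forms in dimension four, Shem-Tov and Silberman \cite{SS} show that
arithmetic quantum limits on real hyperbolic $4$-manifolds are combinations of
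the volume and of measures on totally geodesic hypersurfaces. De Faveri and
Shem-Tov exclude escape of mass in this setting \cite{FS1}, and they exclude the
hypersurfaces for Pitale's lifts \cite{FS2}. Proposition~\ref{prop-away} handles
all subgroups of all our groups at once. It rests on the inequality
$\langle s\rho_L,\lambda\rangle\ge0$ for the exponents of $\pi$. We use that $w$
is abelian at this point, and again in \S\ref{sect-nqs}. For $G\neq\SU(2,1)$ we
do not treat non-abelian $w$. So if there are several cusps, the individual
series $E_c$ need not be covered.

Several steps below have known models. The use of Hecke translates to bound the
mass of thin sets goes back to \cite{RS} and to Bourgain and Lindenstrauss
\cite{BL}. The Diophantine step in Lemma~\ref{lem-tube} is of the kind used in
\cite{BL} and by Silberman and Venkatesh \cite{SV}. The reduction to a
subvariety of minimal dimension is as in \cite{SS}, and Lemma~\ref{lem-recur}
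follows \cite{Lin}. The argument in \S\ref{sect-qs} adapts the method of
Soundararajan \cite{Sou}, with operators in place of multiplicative Fourier
coefficients.

\section{Proofs of equidistribution results}\label{sect-pf}

Let $w\ne0$ have type $\chi$. By \eqref{MS} and Lemma~\ref{lem-m}, the functions
$m(w,t)^{-1/2}E(w,it)$ are bounded in $L^2_{\rm loc}$ as $t\to\infty$. We fix
one of their semiclassical measures $\mu$. For fixed $Y$, relation \eqref{MS}
and Theorem~\ref{thm-mass} give
\begin{equation}\label{tight}
1-CY^{-\theta}+o(1)\le\frac1{m(w,t)}\int_{X_Y}|E(w,it)|^2\le1+o(1).
\end{equation}
So $\mu$ is an $MA$-invariant probability measure on $\Gamma\backslash G$.

\subsection{Sets with few returns}
We regard $G_p/K_p$ as a subset of $\bG(\A_f)/K_f$. For each $z\in G_p/K_p$
strong approximation provides $\gamma_z\in\bG(\Q)$ with $\gamma_zz=K_f$. Then
$E(gz)=E(\gamma_zg)$ for $g\in G$, where on the right $\gamma_z$ acts at the
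real place only.

Fix $V$ and $\lambda$ as in \S\ref{sect-away}. For split primes $p,p'$, possibly
equal, let $\mathcal R(p,p')$ be the set of $h\in\bG(\Q)$ that map a point of
$S_1\cup\dots\cup S_r$ at $p$ to a point of the corresponding set at $p'$. In a
fixed rational representation, the entries of $h^{\pm1}$ have denominators
dividing $D(pp')^{C}$, with constants $C$ and $D$. We call $h$ a \emph{return}
of a set $\Omega\subset G$ if $h\Omega\cap\Omega\ne\emptyset$.

\begin{prop}\label{prop-disp}
Let $\Omega\subset G$ be a Borel set that injects into $\Gamma\backslash G$, and
let $\cP$ be a finite set of split primes that are large in terms of $V$.
Suppose that there is a non-zero $v\in V(F)$ with $hv=\pm v$ for all returns
$h\in\mathcal R(p,p')$ of $\Omega$ and all $p,p'\in\cP$. Then
$\mu(\Omega)\le C_0/|\cP|$.
\end{prop}

\begin{proof}
By Proposition~\ref{prop-away}\,a) and (S2) we have, for each $p\in\cP$,
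\[
\mu(\Omega)\le C_0\sum_{z\in\cS(p,v)}\mu(\gamma_z\Omega).
\]
Since $\mu(\Gamma\backslash G)=1$, it suffices to show that the sets
$\gamma\gamma_z\Omega$, with $\gamma\in\Gamma$, $p\in\cP$ and $z\in\cS(p,v)$,
are pairwise disjoint.

Suppose that $\gamma\gamma_z\Omega$ meets $\gamma_{z'}\Omega$, where
$z'\in\cS(p',v)$. Then $h=\gamma_{z'}^{-1}\gamma\gamma_z$ is a return, and
$hz=z'$. So $hv=\pm v$. If $p\ne p'$, the $p$-component of $hz$ is $K_p$. This
gives $\|z^{-1}v\|=\|v\|$, contrary to Proposition~\ref{prop-away}\,b). If
$p=p'$, then $h\in K^p$, and $h\in K_p$ by Proposition~\ref{prop-away}\,c). Thus
$h$ is a return that lies in $\Gamma$. It follows that $h=1$, $z=z'$ and
$\gamma=1$.
\end{proof}

\subsection{Subvarieties}

\begin{lem}\label{lem-var}
Every proper Zariski closed subset of $G$ has $\mu$-measure zero.
\end{lem}

\begin{proof}
Otherwise take an irreducible closed set $\cY\ne G$ of minimal dimension with
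$\mu(\cY)>0$. If $h\cY\ne\cY$, then $h\cY\cap\cY$ has smaller dimension, and is
a null set. We remove from $\cY$ all these intersections with $h\in\bG(\Q)$, and
intersect the remainder with a small ball. This gives a bounded set $\Omega$ of
positive measure that injects into $\Gamma\backslash G$, and whose rational
returns all stabilize $\cY$.

The Zariski closure of the stabilizer of $\cY$ in $\bG(\Q)$ is a proper
$\Q$-subgroup $\mathbf S$. By Chevalley's theorem $\mathbf S$ is the stabilizer
of a rational line in a rational representation. It acts on this line by a
$\Q$-character $\psi$. Over $F$ the line has a non-zero projection to some
non-trivial irreducible constituent $V$. So there is a non-zero $v\in V(F)$ with
$hv=\psi(h)v$ for all rational returns $h$.

Let $h\in\mathcal R(p,p')$ be a return. At primes not dividing $pp'$ it lies in
a compact group. Hence $\psi(h)=\pm p^ip'^j$ with $|i|,|j|\le C$. Since $\Omega$
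is bounded, we may also assume $C^{-1}\le|\psi(h)|\le C$. Now choose large split
primes with $p_1>C$ and $p_{n+1}>Cp_n^C$. For $p,p'$ among these, the two
conditions force $\psi(h)=\pm1$. Proposition~\ref{prop-disp} gives
$\mu(\Omega)\le C_0/n$ for every $n$, a contradiction.
\end{proof}

\subsection{Entropy}
We use the norm on $\mathfrak g$ given by the Killing form and the Cartan
involution. Let $\mathcal K\subset G$ be compact. Choose $r_0>0$ such that
$\sX\mapsto\Gamma g\exp\sX$ is injective on $\|\sX\|<r_0$ for all
$g\in\mathcal K$. We put
\[
T_\varepsilon=\bigl\{\exp\sX:\ \|\sX\|<r_0,\
\|\Ad(\exp\sX)H_0-H_0\|\le\varepsilon\bigr\}.
\]

\begin{lem}\label{lem-tube}
There is $\eta>0$ such that $\mu(gT_\varepsilon)\ll\varepsilon^\eta$, uniformly
for $g\in\mathcal K$.
\end{lem}

\begin{proof}
Let $V$ be the adjoint representation, $n=\dim G$, and let $\cP$ be the set of
split primes in $[R/2,R]$. The returns $h$ of $gT_\varepsilon$ lie in a bounded
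set, and satisfy
\[
\bigl\|(\Ad h-1)\Ad(g)H_0\bigr\|\ll\varepsilon .
\]
Consider the rows of the matrices $\Ad h-1$ in a rational basis, for all returns
$h\in\mathcal R(p,p')$ with $p,p'\in\cP$. Each row is bounded and has a
denominator of size $O(R^{2C})$. If $n$ of these rows are independent, their
determinant is $\gg R^{-2Cn}$ in absolute value. Then Cramer's rule gives
$1\ll\|\Ad(g)H_0\|\ll\varepsilon R^{2Cn}$.

We take for $R$ a small multiple of $\varepsilon^{-1/(2Cn)}$, so that this is
impossible. Then all these returns fix a common non-zero rational vector. For
small $\varepsilon$, Proposition~\ref{prop-disp} gives
$\mu(gT_\varepsilon)\ll R^{-1}\log R$.
\end{proof}

\begin{lem}\label{lem-ent}
Almost every ergodic component of $\mu$ has positive entropy for $a_2$.
\end{lem}

\begin{proof}
Otherwise there is a non-zero $a_2$-invariant measure $\mu'\le\mu$ with entropy
zero. Take a relatively compact open set $O\subset\Gamma\backslash G$ with
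$\mu'(O)>0$, and choose $\mathcal K$ so that its image contains $O$.

We use a partition as in Ma\~n\'e \cite{Man}. One atom is the complement of $O$.
The set of points of $O$ with first return time $k$ is cut into
$O(4^{k\dim G})$ pieces, such that two points of the same piece differ by
$\exp\sX$ with $\|\sX\|<4^{-k}r_0$. The return time is integrable by Kac's
lemma, so this partition has finite entropy.

For $\mu'$-almost all $x\in O$ and all large $n$, the orbit $xa_2^j$ visits $O$
at some time in $[-n,-n/2]$ and at some time in $[n/2,n]$. Let $x'$ have the
same itinerary as $x$ for $|j|\le n$. Since $\|\Ad a_2^{\pm1}\|\le4$, the
displacement between the two orbits at a visit to $O$ stays smaller than $r_0$
up to the next visit. By the choice of $r_0$ it coincides there with the small
displacement given by the partition. Hence $x'=x\exp\sX$ with
$\|\Ad(a_2^j)\sX\|<r_0$ for $|j|\le n/2$. This implies
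$\exp\sX\in T_\varepsilon$ with $\varepsilon\ll2^{-n/2}$.

By Lemma~\ref{lem-tube} the set of these $x'$ has measure $O(2^{-\eta n/2})$.
The Shannon--McMillan--Breiman theorem shows that $\mu'$ has positive entropy, a
contradiction.
\end{proof}

\subsection{Recurrence}
We fix a split prime $p$, and put
\[
\widehat X=\bigl(\bG(\Q)\cap K^p\bigr)\backslash(G\times G_p),
\qquad\text{so that}\quad\widehat X/K_p=\Gamma\backslash G .
\]
Let $\hat\mu$ be the $K_p$-invariant lift of $\mu$.

\begin{lem}\label{lem-recur}
The measure $\hat\mu$ is $G_p$-recurrent. That is, for each Borel set
$\Omega\subset\widehat X$ and almost all $x\in\Omega$, the set
$\{h\in G_p:xh\in\Omega\}$ is unbounded.
\end{lem}

\begin{proof}
Fix a dominant $\lambda\ne0$. By \eqref{ell} the mean of $E(gz)$ over $z\in S_k$
is $\omega_kE(g)$, where $\omega_k$ is the value at $a^k$ of the spherical
function of $\pi$. Hence
\[
\sum_{k=1}^n\sum_{z\in S_k}\overline{\omega_k}\,E(gz)=C_nE(g),\qquad
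C_n=\sum_{k=1}^n|S_k|\,|\omega_k|^2 .
\]
We pass to a subsequence of the parameters $t$ along which all $\omega_k$ and
$\beta_i$ converge, and keep the same notation for the limits. By (S2),
\begin{equation}\label{recur}
C_n\,\hat\mu(\Omega)\le\sum_{k=1}^n\int_{K_pa^kK_p}\hat\mu(\Omega h)\,dh ,
\end{equation}
where $K_p$ has volume $1$. Indeed, both sides are $K_p$-invariant measures in
$\Omega$, so the inequality can be checked on $\Gamma\backslash G$.

By Lemma~\ref{lem-rec} the sequence $s_k=q^{k/2}\omega_k$ is annihilated by
$\prod_i(1-\beta_i\Sigma)$, and $s_0=1$. Since $|\beta_i|\le1$, each factor is
injective on the sequences that tend to zero. So $s_k$ does not tend to zero,
and $C_n\to\infty$.

Suppose that the sets $\{h:xh\in\Omega\}$, for $x\in\Omega$, all lie in one
compact set. By Fubini's theorem the right-hand side of \eqref{recur} is at most
the volume of that set. So $\hat\mu(\Omega)=0$. The non-recurrent points of any
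Borel set form a countable union of such sets.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-main}}
We use the following case of the theorem of Einsiedler and Lindenstrauss
\cite[Theorem 1.1]{EL} for groups of rank one. It is applied in the same way in
\cite{SS}.

\begin{thm}[Einsiedler--Lindenstrauss]\label{thm-EL}
Let $\hat\mu$ be an $MA$-invariant, $G_p$-recurrent probability measure on
$\widehat X$. Suppose that almost every $A$-ergodic component has positive
entropy, and that almost every point has finite stabilizer in $M\times G_p$.
Then $\hat\mu$ is a convex combination of $A$-invariant homogeneous measures.
Each of these is the invariant probability measure on an orbit of a closed
subgroup $\widehat H\supset A$ of $G\times G_p$.
\end{thm}

Lemmas \ref{lem-ent} and \ref{lem-recur} give the conditions on entropy and
recurrence. The stabilizer of the class of $(g,g_p)$ is isomorphic to the group
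of $\gamma\in\bG(\Q)\cap K^p$ with $g^{-1}\gamma g\in M$. Such a $\gamma$ fixes
$\Ad(g)H_0$. If $\gamma$ is not central, this confines $g$ to a proper
subvariety. By Lemma~\ref{lem-var} the stabilizer is almost always finite. So
Theorem~\ref{thm-EL} applies.

The orbits of the open subgroup $\widehat H\cap(G\times K_p)$ of $\widehat H$
project to orbits of a closed subgroup of $G$. Hence $\mu$ is a convex
combination of invariant probability measures on orbits $\Gamma gH$, where
$A\subset H\subset G$.

Suppose that $H\ne G$. The Zariski closure $\mathbf S$ of the lattice
$\Gamma\cap gHg^{-1}$ is defined over $\Q$. It normalizes the Lie algebra of
$gHg^{-1}$, so it is a proper subgroup. The Borel density theorem, in the form
\cite[Proposition 4.7.1]{Mor}, states that the Zariski closure of a lattice in a
closed linear group contains all hyperbolic elements of that group. Hence
$\Ad(g)H_0\in\operatorname{Lie}\mathbf S$. This holds for every point $\Gamma g$
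of the orbit, and for given $\mathbf S$ it confines $g$ to a proper subvariety.
There are only countably many $\mathbf S$. By Lemma~\ref{lem-var} the orbits
with $H\ne G$ carry no mass. So $\mu$ is the Haar probability measure, and the
theorem holds for $w$ of type $\chi$.

Now let $w=\sum w_\chi$ be abelian. By \eqref{msum} and Lemma~\ref{lem-m} we
have $0\le m(w_\chi,t)\le m(w,t)$ for large $t$. By (S2) and the case just
proved, each semiclassical measure of $m(w,t)^{-1/2}E(w,it)$ is absolutely
continuous. It is $A$-invariant, so by ergodicity it is a multiple of the Haar
measure. Moreover
\[
\cN(w,t;Y)\ll\sum_\chi\cN(w_\chi,t;Y)\ll Y^{-\theta}m(w,t).
\]
So \eqref{tight} holds for $w$, and the total mass is $1$. \qed

\subsection{Proof of Proposition~\ref{prop-pic}}
By Theorem~\ref{thm-main} and \eqref{msum} it suffices to show that
$m(w,t)\sim2\|w\|^2\log t$ for $w$ of type $\chi$. Here $\bL$ is the
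multiplicative group of an imaginary quadratic field, and $\chi$ is a Hecke
character of finite order. Let $\chi'$ be the product of its restriction to the
ideles of $\Q$ and the quadratic character of the field. The formula of
Gindikin--Karpelevich and Langlands \cite{Lan} gives
\[
\Phi(\nu)w=\frac{2^{-\nu}\,\Gamma(\nu)}{\Gamma(1+\nu/2)^2}\;
\frac{L(\nu/2,\chi)\,L(\nu,\chi')}{L(1+\nu/2,\chi)\,L(1+\nu,\chi')}\;
\Psi(\nu)w .
\]
(For the Gaussian Picard group compare \cite[Proposition 1]{BKNPP}.) The
operator $\Psi(\nu)$ is a product of exponential factors, due to the
normalizations, and of normalized intertwining operators at finitely many
primes. The latter are rational in $p^{-\nu/2}$ and unitary on $i\R$
\cite[Theorem 7.9]{Sha}. So $\Psi$ has a bounded logarithmic derivative on
$i\R$. The same holds for the gamma factor when $t\ge1$.

The functional equations give
\begin{align*}
-\tfrac{L'}L(it/2,\chi)&=2\log t+\tfrac{L'}L(1-it/2,\bar\chi)+O(1),\\
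-\tfrac{L'}L(it,\chi')&=\log t+\tfrac{L'}L(1-it,\bar\chi')+O(1).
\end{align*}
On the line with real part $1$ these logarithmic derivatives are $o(\log t)$, by
the Vinogradov-type estimates for Hecke $L$-functions \cite{Col}. Hence
$m(w,t)=(2+o(1))\|w\|^2\log t$. \qed

\section{Mass of the non-constant Fourier terms}\label{sect-mass}

It remains to prove Theorem~\ref{thm-mass}. We fix $w$ of type $\chi$, and put
$f=E^0(w,it)$. Hecke operators commute with taking the constant term. So $f$ is
a Hecke eigenfunction on $Z$, with the same eigenvalues as $E(w,it)$. All
constants in this section are independent of $t$ and $w$.

\subsection{The action of $P_p$}
Let $p$ be good, and put $J_p=\bP(\Z_p)$. Since $G_p/K_p=P_p/J_p$, the space
$L^2(Z)$ is the space of $J_p$-fixed vectors in
\[
L^2\Bigl(\bP(\Q)\big\backslash\bigl(\bG(\A^p)\times P_p\bigr)\big/KK^p\Bigr).
\]
Here $\A^p$ denotes the adeles away from $p$, and $P_p$ carries its left Haar
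measure. The group $P_p$ acts unitarily on this space by
$\sigma(b)\phi(x)=\delta(b)^{-1/2}\phi(xb)$. We note that
$y(xb)=\delta(b)^{1/2\rho}y(x)$.

Let $\cH$ be the invariant subspace of functions with constant term zero. It
contains the restriction of $f$ to each $Z_Y$, and it has no non-zero
$N_p$-fixed vector. Indeed, $N_p$ is normal in $P_p$, so such a vector is left
invariant under $\bN(\Q)N_p$. This group is dense in $\bN(\A)$, so the vector
equals its constant term.

Let $\tau$ be the Hecke operator of a double coset $\bigsqcup_bbK_p$, with
representatives $b\in P_p$. Then
\begin{equation}\label{tau}
\tau=\sum_b\delta(b)^{1/2}\sigma(b),\qquad \tau f=\Lambda f,\qquad
\Lambda=\sum_b\delta(b)^{1/2}\xi(b).
\end{equation}

\subsection{The case $\bL'\ne1$}\label{sect-nqs}
Here we show that the Hecke eigenvalue of $f$ is too large for the space $\cH$.
Let $\lambda_0$ be a cocharacter of $\bT\cap\bL'$ that is a positive multiple of
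$\rho_L$. Let $p$ be a large split prime, and put $a=\lambda_0(p)$. The proof of
the next lemma uses Howe's method for the decay of matrix coefficients (see
\cite[Chapter V]{HT}).

\begin{lem}\label{lem-decay}
For $J_p$-fixed unit vectors $\phi,\phi'\in\cH$ we have
$\langle\sigma(a)\phi,\phi'\rangle=O(p^{-1/2})$.
\end{lem}

\begin{proof}
Let $V$ be a non-trivial irreducible representation of $\bL'$. We first prove
the bound for unit vectors fixed by $\bL'(\Z_p)$, in a unitary representation of
$L'_p\ltimes V(\Q_p)$ without $V(\Q_p)$-fixed vectors. Such a representation has
a projection valued spectral measure $\Pi$ on $V^*(\Q_p)\smallsetminus\{0\}$,
which is equivariant under $L'_p$.

The cocharacter $\lambda_0$ has a non-zero component in each simple factor of
$\bL'$, so $a$ is not scalar on $V^*$. Write $u\in V^*$ as $u_1+u_2$, where
$u_1$ lies in the eigenspace that $a$ expands most, and $u_2$ in the sum of the
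other eigenspaces. Put $\Omega_i=\{u:\|u_i\|<\|u\|\}$. Then $a$ maps the
complement of $\Omega_1$ into $\Omega_2$. Hence
\[
|\langle\sigma(a)\phi,\phi'\rangle|\le
\|\Pi(\Omega_1)\phi\|+\|\Pi(\Omega_2)\phi'\| .
\]
A vector lies in $\Omega_i$ if and only if, after scaling to norm one, its
reduction lies in a certain proper subspace. By \eqref{zeros}, every
$\bL'(\Z_p)$-invariant probability measure gives mass $O(1/p)$ to $\Omega_i$.
This applies to the spectral measures of $\phi$ and $\phi'$, and proves the
bound.

It remains to split $\cH$ into at most two orthogonal $L'_p$-invariant subspaces
of this kind.
\begin{itemize}
\item For $\mathrm{Spin}(n,1)$ the group $\bN$ is abelian. It is the standard
representation of $\bL'=\mathrm{Spin}_{n-1}$, with $n-1\ge3$.
\item For $\mathrm{Sp}(n,1)$ and $F_4^{-20}$, the centre $\bN_2$ of $\bN$ and
the quotient $\bN/\bN_2$ are non-trivial irreducible representations of $\bL'$.
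Their dimensions are $3$ and $4n-4$, respectively $7$ and $8$. We use
$\bN/\bN_2$ on the $\bN_2(\Q_p)$-fixed vectors, and $\bN_2$ on their orthogonal
complement.
\item For $\SU(n,1)$ with $n\ge3$ we have $L'_p=\mathrm{SL}_{n-1}(\Q_p)$. The
Heisenberg group $N_p$ is generated by abelian subgroups $V_1$ and $V_2$, which
are the standard representation and its dual. In a Stone--von Neumann
representation $V_1$ has no fixed vector. Hence the centre of $N_p$ acts
trivially on $\cH^{V_1}$. So $V_2$ acts on $\cH^{V_1}$, and it has no fixed
vector there. We use $V_2$ on $\cH^{V_1}$, and $V_1$ on its orthogonal
complement.\qedhere
\end{itemize}
\end{proof}

Let $\tau$ be the Hecke operator of $K_paK_p$. Let $\lambda$ be the dominant
conjugate of $\lambda_0$, and put $q=p^{\langle2\rho_B,\lambda\rangle}$ and
$h=\langle\rho_L,\lambda_0\rangle$. The sum $\sum_b\delta(b)^{1/2}$ is the
Satake transform of $\tau$ at the character $\delta_{B\cap L}^{-1/2}$. By
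Macdonald's formula (see \cite{Cas}) it has the form
\[
q^{1/2}\sum_{\lambda'}c_{\lambda'}\,p^{\langle\rho_L,\lambda'\rangle},
\]
where $\lambda'$ runs over the cocharacters in the convex hull of $W\lambda_0$,
with $c_{\lambda_0}=1$ and $c_{\lambda'}=O(1)$. On this convex hull
$\langle\rho_L,\cdot\rangle$ attains its maximum only at $\lambda_0$. Therefore
\begin{equation}\label{total}
\sum_b\delta(b)^{1/2}=q^{1/2}p^h\bigl(1+O(p^{-1/2})\bigr).
\end{equation}

Among the cosets $bK_p$ are those with $b\in J_paJ_p$. For these
$\delta(b)=\xi(b)=1$. Their number $n_0$ is the index of $J_p\cap aJ_pa^{-1}$ in
$J_p$, so
\[
\log_pn_0\ \ge\ 2h+\sum_{\alpha\text{ root of }\bN}
\max\bigl(\langle\alpha,\lambda_0\rangle,0\bigr)
=2h+\tfrac12\sum_{\alpha\text{ root of }\bN}|\langle\alpha,\lambda_0\rangle|
=h+\langle\rho_B,\lambda\rangle .
\]
Here we used that the sum of the roots of $\bN$ is orthogonal to $\lambda_0$.
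Thus $n_0\ge q^{1/2}p^h$, and the other cosets contribute only $O(p^{-1/2}n_0)$
to \eqref{total}. Now \eqref{tau} and Lemma~\ref{lem-decay} give
\[
\Lambda=n_0\bigl(1+O(p^{-1/2})\bigr),\qquad
\bigl\|\tau|_{\cH^{J_p}}\bigr\|=O(p^{-1/2}n_0).
\]

We fix $p$ so large that this norm is at most $|\Lambda|/2$ for all $t$. There
is $R>1$ such that the values of $\tau f$ on $Z_Y$ depend only on the values of
$f$ on $Z_{Y/R}$. From $\tau f=\Lambda f$ we get $\cN(Y)\le\frac14\cN(Y/R)$ for
$Y\ge RY_0$. Iteration proves Theorem~\ref{thm-mass} in this case.

\subsection{The case $G=\SU(2,1)$}\label{sect-qs}
Now $\pi$ is tempered, and we have to use many primes. Let $p$ be good and inert
in the imaginary quadratic field that splits $\bG$. We realize $G_p$ with an
antidiagonal hermitian form, and put $a=\mathrm{diag}(p,1,p^{-1})$. Then
$\delta(a)=p^{-4}$ and $y(xa)=y(x)/p$. The $p^4+p$ cosets in $K_paK_p$ have the
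following representatives:
\begin{itemize}
\item the $p^4$ elements $na$, with $n\in\bN(\Z_p)/a\bN(\Z_p)a^{-1}$;
\item $p-1$ central elements $\zeta$ of $N_p$, with coordinate in
$p^{-1}\Z_p^\times$;
\item the element $a^{-1}$.
\end{itemize}
So $p^{-2}\tau=\mathsf U_p+\mathsf Z_p+\mathsf V_p$, where
\[
\mathsf U_p=\pr_{\bN(\Z_p)}\sigma(a),\qquad
\mathsf Z_p=p^{-2}\sum_\zeta\sigma(\zeta),\qquad \mathsf V_p=\sigma(a^{-1}).
\]
These operators act on all functions on $Z$, and operators for different primes
commute. With $\epsilon=(p-1)p^{-2}$ we have $\mathsf U_p\mathsf V_p=1$ and
$\mathsf U_p\mathsf Z_p=\epsilon\,\mathsf U_p$. Put $\beta=\xi(a)+\xi(a)^{-1}$,
so that $|\beta|\le2$. Relation \eqref{tau} gives the first of the following
identities, and applying $\mathsf U_p$ to it gives the second:
\begin{equation}\label{UV}
\mathsf U_pf=(\beta+\epsilon-\mathsf Z_p-\mathsf V_p)f,\qquad
f=\beta\,\mathsf U_pf-\mathsf U_p^2f .
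\end{equation}

Let $\|\cdot\|_Y$ be the norm of $L^2(Z_Y)$. Then
$\|\mathsf V_p\phi\|_Y=\|\phi\|_{pY}$ and $\|\mathsf Z_p\phi\|_Y\le\|\phi\|_Y$.
The operator $\Pi_{p,k}=\mathsf V_p^k\mathsf U_p^k$ is the average over
$a^{-k}\bN(\Z_p)a^k$, so it is an orthogonal projection in each $L^2(Z_Y)$. The
second identity in \eqref{UV} gives
\begin{equation}\label{down}
\cN(Y)\ll\|\Pi_{p,1}f\|^2_{Y/p}+\|\Pi_{p,2}f\|^2_{Y/p^2}.
\end{equation}
By \eqref{UV} we also have $\mathsf U_p^kf=\mathsf D_{p,k}f$ for $k=1,2$, where
$\mathsf D_{p,k}$ is a combination of $1$, $\mathsf Z_p$ and $\mathsf V_p$ with
bounded coefficients. For $p\ne p'$ this gives
\begin{equation}\label{up}
\langle\Pi_{p,k}f,\Pi_{p',k}f\rangle_Y
=\|\mathsf U_p^k\mathsf U_{p'}^kf\|^2_{Y(pp')^k}
=\|\mathsf D_{p,k}\mathsf D_{p',k}f\|^2_{Y(pp')^k}
\ll\cN\bigl(Y(pp')^k\bigr).
\end{equation}

Let $Y$ be large and $R=Y^{1/4}$. Let $\cP$ be the set of inert primes in
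$[R/2,R]$, so that $|\cP|\gg R/\log R$. We sum \eqref{down} over $\cP$. For one
of the values $k=1,2$ we obtain
\[
|\cP|\,\cN(Y)\ll
\Bigl\langle\sum_{p\in\cP}\Pi_{p,k}f,\ f\Bigr\rangle_{Y/R^k}.
\]
We apply the Cauchy--Schwarz inequality and expand the square. We use \eqref{up}
for $p\neq p'$ and the trivial bound for $p=p'$. This gives
\begin{equation}\label{convex}
\cN(Y)^2\le C_1\,\cN(Y/R^k)\,\cN(YR^k/16)
+C_1\,Y^{-1/4}(\log Y)\,\cN(Y^{1/2})^2 .
\end{equation}

Let $\vartheta(Y)=Y^{1/8}(\log Y)^{-B}$, where $B>0$ is so large that
$2C_1(15/16)^B\le\frac18$. Since $f$ decreases rapidly, the number
$\mathsf M=\sup_{Y\ge Y_0}\vartheta(Y)\cN(Y)$ is finite. We have
\[
\frac{\vartheta(Y)^2}{\vartheta(Y/R^k)\,\vartheta(YR^k/16)}
\le2\Bigl(1-\frac{k^2}{16}\Bigr)^B,\qquad
\frac{\vartheta(Y)^2}{\vartheta(Y^{1/2})^2}\le Y^{1/8}.
\]
So \eqref{convex} implies
\[
\bigl(\vartheta(Y)\cN(Y)\bigr)^2\le
\bigl(\tfrac18+C_1Y^{-1/8}\log Y\bigr)\mathsf M^2\le\tfrac14\mathsf M^2
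\qquad(Y\ge Y_1),
\]
with $Y_1$ independent of $t$. Hence $\mathsf M$ is the supremum over
$[Y_0,Y_1]$, and $\mathsf M\ll\cN(Y_0)$. We conclude that
$\cN(Y)\ll Y^{-1/9}\cN(Y_0)$. This completes the proof of
Theorem~\ref{thm-mass}. \qed

\end{document}
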